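# Fréchet Distance in Almost Quadratic Time and Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider two polygonal curves in $\mathbb R^d$, for a fixed $d$, that have $m\le n$ vertices with integer coordinates of $O(\log n)$ bits. The classical algorithm for their Fréchet distance takes about $mn$ time and stores a row of a dynamic programming table. We show that nearly all of this memory can be saved at almost no cost in time. For any fixed $\varepsilon>0$, we compute the Fréchet distance exactly in $O(mn^{1+\varepsilon})$ expected time with $(\log n)^{O(1/\varepsilon)}$ bits of working space. Another choice of parameters gives $mn^{1+o(1)}$ expected time and $n^{o(1)}$ space. For $m=n$, the product of time and space thus falls from about $n^3$ to $n^{2+o(1)}$. The same bounds hold deterministically for the discrete Fréchet distance. The method also decides reachability in an embedded layered planar digraph with $N$ vertices in $O(N^{1+\varepsilon})$ time and polylogarithmic space.

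## 1 Introduction

The Fréchet distance compares two curves while respecting the order of their points. Regard $\tau=(v_1,\dots,v_n)$ and $\sigma=(w_1,\dots,w_m)$ as piecewise linear maps from $[1,n]$ and $[1,m]$ to $\mathbb R^d$, where $2\le m\le n$. A *matching* is a curve from $(1,1)$ to $(n,m)$ that is nondecreasing in both coordinates. Its cost is the maximum of $\|\tau(x)-\sigma(y)\|$ over its points $(x,y)$. The *Fréchet distance* $d_F(\sigma,\tau)$ is the least cost of a matching. The *discrete Fréchet distance* $\tilde d_F(\sigma,\tau)$ uses sequences of integer points with steps $(1,0)$, $(0,1)$ and $(1,1)$ instead.

Alt and Godau [2] computed $d_F$ in $O(mn\log(mn))$ time, and Eiter and Mannila [9] computed $\tilde d_F$ in $O(mn)$ time. Logarithmic factors were removed by Agarwal et al. [1], Buchin et al. [4], and Cheng and Huang [7]. Chan and Hair [6] have now reached $n^2(\log\log n)^{O(1)}/\log^2 n$ for $m=n$. Little room seems to be left. By a reduction of Bringmann [3], a strongly subquadratic algorithm would beat exhaustive search for CNF satisfiability by an exponential factor. For clauses of unbounded width, no such speedup is known [12].

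Memory is less well understood. The dynamic program stores $\Theta(m)$ reachability intervals, and the faster algorithms add lookup tables. Savitch's recursion [13] uses polylogarithmic space but quasipolynomial time. Chakraborty and Tewari [5] decide reachability in an $n\times n$ layered grid graph, which covers $\tilde d_F$, in $O(n^\varepsilon)$ space and $n^{O(1/\varepsilon)}$ time. Chmel et al. [8] compute $\tilde d_F$ in polynomial time and logarithmic space with the help of $n/2^{\Omega(\sqrt{\log n})}$ bits of catalytic memory. These results do not say whether the time can stay near $mn$ when the space is small.

We show that it can, even for the continuous distance. We use a word RAM with words of $\Theta(\log n)$ bits. The input is read-only, its coordinates are integers of $O(\log n)$ bits, and space refers to the writable memory. We compute the rational number $d_F(\sigma,\tau)^2$ in $O(mn^{1+\varepsilon})$ expected time and $(\log n)^{O(1/\varepsilon)}$ bits. The output is always correct. For $\tilde d_F$ the algorithm is deterministic.

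Our first contribution is a cost measure for reachability queries under which the subqueries of a $k$-way recursion are charged to almost disjoint regions. The second is a schedule that loses only a polylogarithmic factor per level of the recursion, independently of $k$. The third is a treatment of the continuous case, in which many different paths can run through the same cells.

Several ingredients are borrowed. The exchange of crossing paths is standard; see [2, 6]. Remembering one extreme position on each of $k$ lines comes from Chakraborty and Tewari [5]. Sharing time equally among doubling budgets is the idea of the restart schedule of Luby, Sinclair and Zuckerman [11]. The random offset is an instance of the shifting technique [10]. The term *door* is from [4].

## 2 Background

### 2.1 Door systems

A *door system* is a digraph with layers $0,\dots,L$. Layer $t$ consists of the *positions* $1,\dots,W_t$, ordered from left to right, and edges go from each layer to the next. Every layer is partitioned into intervals called *doors*, and one end of each door is its *strong end*. We require two properties.

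* **(D1)** If $(x,y)$ and $(x',y')$ are edges between the same two layers, then so are $(\min(x,x'),\min(y,y'))$ and $(\max(x,x'),\max(y,y'))$.
* **(D2)** If $p$ and $q$ are in the same door and $p$ is nearer to the strong end, then every successor of $q$ is a successor of $p$, and every predecessor of $p$ is a predecessor of $q$.

Let $N$ be the total number of doors, and let $\lambda=\log N$. We assume that $N$ is large and $W_t\le N^{O(1)}$. The system is accessed by two operations, each using $O(\lambda)$ time and $O(1)$ words. One returns the door of a position and its strong end. The other tells whether a position is joined by an edge to a given interval of an adjacent layer.

A system is *simple* if every door is a single position. A layered digraph without edge crossings, given by sorted arrays of successors and predecessors, is a simple system. Reversing the order of positions, or the direction of all edges, turns a door system into a door system.

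We write $p(t)$ for the position of a path $p$ in layer $t$. By (D1), the pointwise minimum and maximum of two paths over the same layers are paths. Together with (D2), this gives the following result. We refer to part (i) as *crossing*.

**Lemma 1.** *(i) If $t\le t'$ and two paths satisfy $p(t)\le q(t)$ and $p(t')\ge q(t')$, then $p(t)$ reaches $q(t')$ and $q(t)$ reaches $p(t')$. (ii) The positions of a door that are reachable from a set in an earlier layer form an interval.*

### 2.2 Fréchet distance

Fix $\delta\ge 0$ and an integer $G=n^{O(1)}$. A point $(x,y)$ is *free* if $\|\tau(x)-\sigma(y)\|\le\delta$. The free points of each cell $[i,i+1]\times[j,j+1]$ form a convex set [2].

Assign the sides $\{i\}\times[j,j+1]$ and $[i,i+1]\times\{j\}$ to layer $i+j-2$. The sides of one layer form a staircase. Each side contributes its own $G+1$ equally spaced points as positions, and we order the positions along the staircase from top left to bottom right. There is an edge from $p$ to $q$ when both are free, $p$ is on the left or bottom side of a cell, $q$ is on the top or right side of that cell, and $p\le q$ in both coordinates.

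The free positions on a side form a door, whose strong end is the bottom or left one. The other positions on that side form at most two doors without edges. So $N=\Theta(mn)$, (D2) holds, and both access operations reduce to binary searches.

To check (D1), take edges $(p,q)$ and $(p',q')$ such that $p$ precedes $p'$ and $q'$ precedes $q$. They must belong to the same cell. If $p$ is on the bottom side, so is $p'$, and $(p,q')$ is an edge by (D2). If $p$ is on the left side, then $q'$ is on the top side or is above $q$ on the right side, so $(p,q')$ is again an edge. By symmetry, $(p',q)$ is an edge.

We ask for a path from $(1,1)$, taken on the left side of the first cell, to $(n,m)$, taken on the right side of the last cell. Let $\delta_G$ be the least $\delta$ for which it exists. Convexity gives $d_F\le\delta_G$. Conversely, follow an optimal matching from cell to cell, treating a passage through a corner as passages through two sides, and round its crossing points down to multiples of $1/G$. Rounding preserves monotonicity. Hence $\delta_G\le d_F+\Delta/G$, where $\Delta=n^{O(1)}$ bounds the diameter of the input.

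By [2], $d_F$ is the distance between two endpoints, between a vertex and an edge, or between a vertex and the point where the bisector of two vertices crosses an edge. Thus $d_F^2$ is a fraction with denominator at most some $Q=n^{O(1)}$. Choose $G>4\Delta^2Q^2$. Then $|\delta_G^2-d_F^2|<1/(2Q^2)$, so the continued fraction of $\delta_G^2$ determines $d_F^2$. Since $G^2\delta_G^2$ is an integer, it can be found by binary search.

For $\tilde d_F$, place each pair $(i,j)$ in layer $i+j-2$, ordered by $i-j$. Join free pairs by the three allowed steps, and subdivide each diagonal step. No two edges cross, so this system is simple.

**Lemma 2.** *Computing $d_F^2$ reduces to $O(\log n)$ reachability questions in door systems with $N=\Theta(mn)$ and $L=O(n)$. The same holds for $\tilde d_F^2$ with simple systems.*

## 3 Overview of the decision procedure

We cut the layers into about $k$ slabs. On each boundary between slabs we store one position, a *floor*, to the left of which no solution passes. Recursive queries in single slabs raise the floors. There are $\log_k L$ levels. If each level multiplies the work by $\lambda^{O(1)}$, then $k=\lambda^{O(1/\varepsilon)}$ gives the desired bounds. Three obstacles stand in the way.

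First, a slab receives many queries, so a query cannot be allowed to cost the size of its slab. In Section 4 we charge a query only for the region that a depth-first search would sweep. There are four directions in which to search, and we take the cheapest.

Second, many positions may be reachable through one expensive common path. Confirming each of them would pay for that path repeatedly. Leaving them unconfirmed may waste time on unreachable parts of the graph. In Section 5 we run one search for every power of two. Each search provisionally trusts whatever it cannot refute within its budget.

Third, floors can move inside doors, and one such move can force a move on every earlier boundary. We therefore make the width of a region much more expensive than its length. If the region meets two doors on some boundary, its width pays for all these moves. Otherwise a few direct passes answer the query. This is done in Section 6.

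## 4 Queries and their weights

Fix a power of two $k$ with $\lambda^3\le k\le N$. Let $K=k^3$, except that $K=1$ for simple systems.

### 4.1 Regions

A *region* consists of one possibly empty interval in each layer. The *hull* of a set of positions is the smallest region containing it. The *excess* of a nonempty interval is the number of doors that it meets, minus one; an empty interval has excess zero. The *weight* $\mathrm{wt}(R)$ of a region $R$ is the sum of $1+K\cdot\text{excess}$ over its nonempty intervals.

Each unit of excess corresponds to two adjacent positions in different doors. In a simple system, the weight is just the number of positions. This gives a packing bound.

**Lemma 3.** *Suppose that $q$ regions lie in a region $H$ that spans at most $\ell+1$ layers, and that no position is in more than two of them. Their total weight is at most $2\,\mathrm{wt}(H)+q(\ell+1)$. In a simple system it is at most $2\,\mathrm{wt}(H)$.*

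A *query* $(X,Y)$ asks whether there is a path from an interval $X$ of layer $s$ to an interval $Y$ of layer $e>s$. Let $F_t$ be the set of positions in layer $t\in[s,e]$ that are reachable from $X$. Let $Y^+=[\min Y,\infty)$. If there is a path from $X$ to $Y^+$, there is a pointwise least one, $\pi$. The answer is yes exactly when $\pi$ exists and $\pi(e)\in Y$.

The *forward-left region* of the query has the intervals $[\min F_t,\pi(t)]$ if $\pi$ exists. Otherwise it is the hull of the sets $F_t$. Reversing the order of positions defines the *forward-right region*. It extends from the greatest path from $X$ to $[1,\max Y]$ up to $\max F_t$, and is the hull of the $F_t$ if there is no such path. Reversing the edges and exchanging $X$ and $Y$ defines two *backward* regions. The *weight of the query* is the least weight of its four regions. It is at most $KN$.

### 4.2 The recursive procedure

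We construct a procedure $\mathrm{Test}_h(X,Y,b)$ for queries with $e-s\le k^h$. It returns yes, no, or unknown, and the answers yes and no are always correct. A call is *faulty* if it returns unknown although the weight of the query is at most the *budget* $b$. Every call will be faulty with probability at most $N^{-6}$. Budgets above $KN$ are reduced to $KN$.

By symmetry, we only describe how to succeed when the forward-left region has weight at most $b$. The procedure runs all four symmetric versions.

For $h=0$, scan at most $b$ doors that meet $X$, from left to right. In each, take the position $p\in X$ nearest to the strong end. Stop at the first $p$ with an edge to $Y^+$, and report whether it has an edge to $Y$. This is correct because $p$ is then in the door of $\pi(s)$ and has an edge to $\pi(e)$ by (D2). If $X$ is exhausted, report no. This takes $O(\lambda b)$ time and is never faulty.

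### 4.3 Slabs and floors

Let $h\ge1$ and $\ell=k^{h-1}$. Choose a residue modulo $\ell$, and let $t_1<\dots<t_r$ be the layers strictly between $s$ and $e$ with this residue. So $r\le k$. Put $t_0=s$ and $t_{r+1}=e$. Layer $t_j$ is *boundary $j$*, and the layers from $t_j$ to $t_{j+1}$ form *slab $j$*. A *traversal* of a slab is a path through all its layers. Queries in one slab are passed to $\mathrm{Test}_{h-1}$. If $r=0$, one such call suffices, so assume that $r\ge1$.

Let $H$ be the forward-left region of $(X,Y)$, let $\mu=\mathrm{wt}(H)$, and let $H^j$ be the part of $H$ in slab $j$. Note that $\sum_j\mathrm{wt}(H^j)\le2\mu$. If $\pi$ does not exist, put $\pi(t)=\infty$. A position of layer $t$ is *reached* if it is in $F_t$, and *dead* if it is reached and smaller than $\pi(t)$. Dead positions lie in $H$. Everything reachable from a dead position is dead, since otherwise crossing would give a path from $X$ to $Y^+$ that is somewhere to the left of $\pi$.

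Consider a query $(A,B)$ in slab $j$ with $\min A\le\pi(t_j)$ and $\min B\le\pi(t_{j+1})$, and suppose that all positions of $A$ up to $\pi(t_j)$ are reached. If $\max A<\pi(t_j)$, everything reachable from $A$ is dead. Otherwise $\pi(t_j)\in A$, so the least path for $(A,B)$ is at most $\pi$. Moreover, any position to the left of $\pi$ that is reachable from $A$ is reached, as we see by taking the minimum of its path with $\pi$. In both cases the forward-left region of $(A,B)$ lies in $H^j$.

**Lemma 4.** *If $\min A\le\pi(t_j)$, $\min B\le\pi(t_{j+1})$, and all positions of $A$ up to $\pi(t_j)$ are reached, then the query $(A,B)$ in slab $j$ has weight at most $\mathrm{wt}(H^j)$.*

For $1\le j\le r$ we keep a floor $x_j$ on boundary $j$, initially $1$. Write
$$P_j=\{x_j\},\qquad P_j^+=[x_j,\infty),\qquad P_0=P_0^+=X,\qquad P_{r+1}=P_{r+1}^+=Y^+ .$$
For $0\le j\le r$, *link $j$* is *valid* if there is a path from $P_j$ to $P_{j+1}$. Floors are raised by two rules only.

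* **(R1)** If there is no path from $[x_j,u]$ to $P_{j+1}^+$, set $x_j=u+1$.
* **(R2)** If there is no path from $P_j^+$ to $[x_{j+1},u]$, set $x_{j+1}=u+1$.

Both rules preserve $x_j\le\pi(t_j)$. So the answer is no if a floor leaves its layer, or if $X$ has no path to $P_1^+$. If all links are valid, the floors lie on a path from $X$ to $Y^+$, and hence on $\pi$.

We also claim that a reached position to the left of $x_j$ has no path to $P_{j+1}^+$. Rule (R1) preserves this. As long as it holds, every reached position in $P_{j+1}^+$ is reachable from $P_j^+$. So (R2) never passes a reached position, and it preserves the claim too.

**Lemma 5.** *We always have $x_j\le\pi(t_j)$. A reached position to the left of $x_j$ has no path to $P_{j+1}^+$, and (R2) never passes a reached position. If all links are valid, then $x_j=\pi(t_j)$ for all $j$, and $(X,Y)$ has the same answer as $(P_r,Y)$.*

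## 5 Scheduling the subqueries

### 5.1 The scheduler

Let $\beta_0=k^2\ell$, except that $\beta_0=1$ for simple systems. Each link $j$ has a *mark* and a counter $c_j$, both initially zero. Whenever $x_j$ changes, the marks of links $j-1$ and $j$ are reset to zero. Counters are never reset.

A clock runs through the ticks $1,2,3,\dots$. At each tick we go through the powers of two $a$ that divide it. For each $a$, we take the first link $j$ whose mark is less than $a$, if there is one, and perform the following *step of size $a$* on it.

1. Let $\beta$ be the largest power of two that has a multiple in $(c_j,c_j+a]$. Add $a$ to $c_j$. All recursive calls of this step use budget $\beta$.
2. If the call on $(P_j,P_{j+1})$ returns yes, set the mark to $\infty$ and end the step. Otherwise set the mark to $a$.
3. If $j=0$ and the call on $(X,P_1^+)$ returns no, answer no. If $j\ge1$, search for a value $u$ for (R1). Apply (R1) only if $\beta\ge\beta_0$ or the call on $(\{u+1\},P_{j+1}^+)$ returns yes.
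4. If $j<r$, search for a value $u$ for (R2), and apply (R2).

Each search is a binary search that moves right exactly when the recursive call returns no. It outputs the last value for which no was returned; if there is none, the floor stays. So if the calls return no for all values up to $u^*$, the output is at least $u^*$. We answer no if a floor leaves its layer. When all marks are $\infty$, we return the result of the call on $(P_r,Y)$ with budget $b$.

Line 1 has three consequences. The budget of a step is at least its size. At most $c_j/\beta$ steps on link $j$ have budget at least a given power of two $\beta$. Finally, any consecutive steps on one link with total size at least $\beta$ include a step with budget at least $\beta$.

In $T\le N^{O(1)}$ ticks the sizes add up to $O(\lambda T)$. So the budgets of the steps add up to $O(\lambda^2T)$, and those of all recursive calls add up to $O(\lambda^3T)$. For the rest of this section, assume that no call is faulty.

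### 5.2 Leaders and gaps

Fix $j\ge1$. A reached position $z$ on boundary $j$ is a *leader* if some traversal of slab $j$ from $z$ ends to the right of every traversal from a smaller reached position. Let $\gamma_z$ be the greatest traversal from $z$. By crossing,

$$\text{everything reachable in slab } j \text{ from reached positions smaller than } z \text{ is strictly left of } \gamma_z. \tag{1}$$

In particular, the paths $\gamma_z$ are strictly increasing in $z$. For a dead leader $z$, let $\mathcal O(z)$ be the part of $H^j$ strictly between the paths of the previous and the next leader. A missing leader imposes no restriction. No position lies in more than two of these regions. We also put $\mathcal O(\pi(t_j))=H^j$ and $\mathcal O(X)=H^0$.

The *front* of boundary $j$ is its least reached position with a path to $P_{j+1}^+$, or $\infty$ if there is none. It never decreases. A finite front is a leader, and it lies between $x_j$ and $\pi(t_j)$.

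Let $z$ be a finite front. We claim that three kinds of queries have weight at most $\mathrm{wt}(\mathcal O(z))$. If $z=\pi(t_j)$, this follows from Lemma 4. So suppose that $z$ is dead. Everything reachable from $z$ then lies in $H$ and, by (1), to the left of the path of the next leader. It remains to stay to the right of the path $\gamma$ of the previous leader, which ends to the left of $P_{j+1}^+$.

* **The query $(\{z\},P_{j+1}^+)$.** Its forward-right region begins at $\gamma_z>\gamma$.
* **The query $(\{z\},\{x_{j+1}\})$, if its answer is yes.** Its forward-right region begins at the greatest path from $z$ to $x_{j+1}$. This path is strictly right of $\gamma$, since otherwise the previous leader would reach $x_{j+1}$ by crossing.
* **A query $([z,\infty),[x_{j+1},u])$, if the least traversal $\rho$ from $z$ ends to the right of $u$.** By (D1), $\rho$ is the least path for this query. By crossing, any position left of $\rho$ that is reachable from $[z,\infty)$ is reachable from $z$. No position on or left of $\gamma$ is reachable from $z$, since $z$ would then reach the end of $\gamma$. So the forward-left region lies in $\mathcal O(z)$.

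Now suppose that $x_j$ is the front but link $j$ is invalid. Then $j<r$. Let $y>x_{j+1}$ be the least position of $P_{j+1}^+$ that $P_j$ reaches. We call $y$ the *goal*. By crossing, $P_j^+$ has no path to $[x_{j+1},y-1]$. By Lemma 5, no position of this interval is reached. So $y\le\pi(t_{j+1})$, and $y$ is the first reached position of its door.

If $y$ is the end of the least traversal from $P_j$, the queries of line 4 with $u<y$ are of the third kind. Otherwise, let $y'$ be the largest position below $y$ that $P_j$ reaches. By crossing, no traversal of the slab ends strictly between $y'$ and $y$. Let $\mathcal G(y)$ be the hull of the positions in the slab that can reach this gap. It contains the backward regions of the queries of line 4 with $u<y$.

By crossing again, $\mathcal G(y)$ is strictly right of every traversal that ends at or before $y'$, and strictly left of every traversal that ends at or after $y$. So $\mathcal G(y)\subseteq H^j$, and the regions $\mathcal G(y)$ for different $y$ are disjoint.

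The same holds for $j=0$ when $X$ has a path to $P_1^+$. The three kinds of queries are covered by Lemma 4. No traversal ends in a gap, since it would start in the interval $X$ or cross a path from $X$ to $y'$ or $y$.

**Lemma 6.** *Suppose that $z=x_j$ is the front of boundary $j$, or that $j=0$ and $z=X$ has a path to $P_1^+$. If link $j$ is valid, a step on it of size at least $\mathrm{wt}(\mathcal O(z))$ sets its mark to $\infty$. If it is invalid with goal $y$, a step on it of sufficient size raises $x_{j+1}$ to $y$. Size $\mathrm{wt}(\mathcal O(z))$ suffices if $y$ is the end of the least traversal from $z$, and size $\mathrm{wt}(\mathcal G(y))$ suffices otherwise.*

### 5.3 Blocks

We next bound the work for passing reached positions. Fix $j\ge1$, and let $Z$ be the set of reached positions on boundary $j$ that are smaller than the current front. They are all dead. Two of them are *related* if they share a door or reach a common position in slab $j$. Take the finest partition of $Z$ into consecutive groups that keeps related positions together. Its groups are the *blocks*. The *span* of a block is the smallest interval containing it. As the front advances, blocks only grow and merge.

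Let $C$ be the set of positions in the slab that are reachable from a block, and let $q$ be a path in the slab that starts in the span. We claim that $q$ lies in the hull of $C$, and that it ends in $C$ if it is a traversal. This is clear if $q$ starts in the block. Otherwise it starts at an unreached position between two related ones. By Lemma 1(ii), these two do not share a door. So there are paths $\alpha,\alpha'$ from them that meet in some layer $t^*$. By crossing, $q(t)\in C$ for $t\ge t^*$. For $t<t^*$, either $\alpha(t)<q(t)<\alpha'(t)$, or crossing again gives $q(t)\in C$. This proves the claim.

A step on link $j$ is a *block step* if it starts with $x_j$ in the span of a block. Its *target* $u$ is the last position of that block. Let $\gamma$ be the path of the last leader smaller than $x_j$. Let $\mathcal R$ be the part of the hull of $C$ on or to the right of $\gamma$, or the whole hull if there is no such leader. Then $\mathcal R\subseteq H^j$.

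By the claim, each query $([x_j,u'],P_{j+1}^+)$ with $u'\le u$ has answer no. Its forward-right region lies in $\mathcal R$. Indeed, if there is a traversal from $[x_j,u']$, the greatest one is at least $\gamma$ by (D1). If there is none, everything reachable from $[x_j,u']$ is to the right of $\gamma$ by crossing.

Define the *difficulty* of the step as
$$\mathrm{wt}(\mathcal R)+\begin{cases}\mathrm{wt}(\mathcal O(u+1))&\text{if } u+1 \text{ is the front},\\ \beta_0&\text{otherwise.}\end{cases}$$
In the second case, $u$ is the last reached position of its door. If the budget is at least the difficulty, line 3 moves $x_j$ past $u$. In the first case this is because the search outputs exactly $u$, and the extra call is of the first kind in Section 5.2.

A block step *fails* if it leaves $x_j\le u$. The next step on link $j$ is then a block step with target at least $u$, because (R2) cannot pass $u$. An *epoch* is a maximal run of failing block steps among the steps on link $j$. The step on link $j$ that follows an epoch passes all its targets. The *record* of an epoch is a step of maximum difficulty in it. Every budget in the epoch is less than this difficulty. So by line 1, the sizes in the epoch add up to less than twice this difficulty.

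It remains to pack the regions $\mathcal R$ of the records. Take any three records in chronological order, and index their data by $1,2,3$. Let $f_1$ be the front at the first record. Suppose that $\mathcal R_1$ meets $\mathcal R_2$. If $u_2<f_1$, the second block was contained in a different block at the time of the first record. Then $C_1$ and $C_2$ are disjoint. By crossing, $C_1$ is to the left of $C_2$ in every layer, a contradiction. So $u_2\ge f_1$, and the floor at the third record exceeds $f_1$. Thus $\mathcal R_3$ lies on or to the right of $\gamma_{f_1}$, whereas $\mathcal R_1$ is strictly left of it by (1).

**Lemma 7.** *The sizes of the failing block steps on link $j$ add up to at most twice the total difficulty of the records. The records have distinct targets, and no position lies in more than two of their regions $\mathcal R$.*

### 5.4 Counting the ticks

Consider the first $T\le N^{O(1)}$ ticks. At any moment, let $j$ be the first invalid link. The floors $x_1,\dots,x_j$ are reached, and we call $X,x_1,\dots,x_j$ the *stack*. By Lemma 5, an element of the stack cannot change before the next one does. So each element keeps the same predecessor while it is on the stack, and all stack elements form a tree with root $X$.

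We divide time into *phases* of three types.

* **Type A.** $P_j$ has no path to $P_{j+1}^+$. The phase lasts until $x_j$ changes, or until termination if $j=0$.
* **Type B.** $P_j$ has a path to $P_{j+1}^+$, with goal $y$. The phase lasts until $x_{j+1}\ge y$.
* **Final.** All links are valid.

The stack is constant during a phase. Each reached position gives at most one phase of type A, and each goal gives at most one of type B.

For a phase $\varphi$ of type A or B, consider the steps on link $j$ that occur during $\varphi$ without ending it. Include also the step that set the mark held by link $j$ at the start of $\varphi$, if this mark is nonzero. That step was made with the same two floors. Let $g(\varphi)$ be twice the largest size of these steps, or $1$ if there are none. Then the mark of link $j$ stays below $g(\varphi)$, and a step of size $g(\varphi)$ on it ends the phase.

For a valid link that leaves a stack element $z$, let $v$ be the least power of two that is at least $\mathrm{wt}(\mathcal O(z))$. Let $S$ be the sum of all $g(\varphi)$ and of $\mathrm{wt}(\mathcal O(z))$ over all internal nodes $z$ of the tree. We show that
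$$T=O(\mu+\lambda S). \tag{2}$$

During $\varphi$, give link $j$ the *demand* $g(\varphi)$, and give each earlier link the demand $\min(v,g(\varphi))$. In the final phase, give each link the demand $v$. Charge each tick to the first link whose mark is below its demand, and let $a$ be this demand. By Lemma 6, a mark that is at least $v$ is $\infty$. So all earlier links have marks at least $a$. They keep these marks while the part of the stack leading to the charged link is unchanged. Hence, within $a$ ticks, the charged link gets a mark at least $a$, or it leaves the stack, or, if it is link $j$, the phase ends.

The final phase therefore takes $O(\sum_j\mathrm{wt}(H^j))=O(\mu)$ ticks. The first invalid link is charged at most $g(\varphi)$ ticks in phase $\varphi$. Each tree edge is charged at most $a$ ticks with demand $a$, over all phases together.

Fix $a$. There are at most $S/a$ phases with $g(\varphi)\ge a$, so the union of their stacks is a subtree with at most $S/a$ leaves. An edge charged with demand $a$ belongs to this subtree, and it leaves a node $z$ with $\mathrm{wt}(\mathcal O(z))>a/2$. There are at most $2S/a$ such nodes. In a rooted tree, the number of edges leaving a set of nodes is at most the size of the set plus the number of leaves. So at most $3S/a$ edges are charged with demand $a$. Summing over the $O(\lambda)$ values of $a$ proves (2).

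We now bound $S$. Let $d_j$ be the number of doors that $H$ meets on boundary $j$. Let $M_j$ be the number of moves of $x_j$ that pass a reached position. Boundary $j$ has at most $M_j+1$ stack elements, at most $M_j+1$ epochs, and at most $d_j$ goals.

Lemma 6 bounds $g(\varphi)$ for type B, and it uses each region $\mathcal O(z)$ or $\mathcal G(y)$ at most once. For type A with $j=0$, Lemma 4 gives $g(\varphi)\le2\,\mathrm{wt}(H^0)$. For type A with $j\ge1$, the steps that define $g(\varphi)$ are failing block steps, and different phases use different steps. So Lemma 7 applies. The records on link $j$ use each $\mathcal O(u+1)$ at most once, and at most $d_j$ of them use $\beta_0$. Applying Lemma 3 to the regions $\mathcal O$, $\mathcal G$ and $\mathcal R$ in each slab gives
$$S=O\Big(\mu+\ell\sum_j(M_j+1)+\beta_0\sum_jd_j\Big). \tag{3}$$
In a simple system, the terms with $\ell$ do not arise in Lemma 3, there are $O(\mu)$ phases, and $\beta_0\sum_jd_j\le\mu$. So $S=O(\mu)$ in that case.

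For a general system, we bound $M_j$ using the condition in line 3. Let $I_j$ be the number of steps on link $j$ with budget at least $\beta_0$. Any other move counted by $M_j$ lands on a position with a path to $P_{j+1}^+$. If this position is unreached, the move passed the last reached position of a door, which happens at most $d_j$ times. If it is reached, then $x_j$ cannot move again until $x_{j+1}$ passes a reached position. With $M_{r+1}=0$, we obtain
$$M_j\le I_j+d_j+M_{j+1}+1 .$$

Let $E$ be the total excess of $H$ on the boundaries $1,\dots,r$, and suppose that $E\ge1$. Then $\sum_jd_j\le r+E\le 2kE$. Also $\sum_jI_j=O(\lambda T/\beta_0)$ by line 1. Hence $\sum_j(M_j+1)=O(k^2E+k\lambda T/\beta_0)$. Since $\beta_0=k^2\ell$, (2) and (3) give
$$T=O\big(\lambda(\mu+k^3\ell E)\big)+O(\lambda^2T/k).$$
As $k\ge\lambda^3$, the last term is at most $T/2$.

**Lemma 8.** *Suppose that $\mu\le b$ and no call is faulty. In a simple system, the scheduler answers within $O(\lambda\mu)$ ticks. In a general system with $E\ge1$, it answers within $O(\lambda(\mu+k^3\ell E))$ ticks.*

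## 6 Completing the algorithm

### 6.1 Narrow boundaries

Suppose that $E=0$. On each boundary $1,\dots,r$, the interval of $H$ lies in one door, so all its positions are reached by Lemma 1(ii). We use two direct procedures. They answer each subquery by trying the budgets $1,2,4,\dots$ in turn.

The first procedure starts with $Z_0=X$. By binary search, it computes the smallest interval $Z_{j+1}$ that contains the ends of all traversals from $Z_j$. It answers no if some $Z_j$ is empty or if $Z_r$ has no path to $Y$. This answer is correct on any input because $F_{t_j}\subseteq Z_j$. If $E=0$ and $\pi$ does not exist, then $Z_j=F_{t_j}$ for all $j$. So the procedure does answer, and Lemma 4 applies to all its subqueries.

The second procedure starts with fresh floors. It applies (R2) as far as possible for $j=0,\dots,r-1$, and then (R1) as far as possible for $j=r,\dots,1$. It checks that all links are valid, and if so returns the answer to $(P_r,Y)$. This is correct on any input by Lemma 5.

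Suppose that $E=0$ and $\pi$ exists. If $x_j=\min F_{t_j}$, the least traversal from $P_j^+$ is at most $\pi$, so it starts at a reached position. By induction, the first pass sets $x_j=\min F_{t_j}$ for all $j$. The positions from there up to $\pi(t_j)-1$ are dead, so the second pass sets $x_j=\pi(t_j)$. Again the procedure answers, and Lemma 4 applies to all its subqueries.

Both procedures ask $O(\lambda)$ subqueries per slab.

**Lemma 9.** *If $E=0$ and no call is faulty, one of the two procedures answers, using recursive calls of total budget $O(\lambda\mu)$.*

### 6.2 Time and space

A *trial* of $\mathrm{Test}_h(X,Y,b)$ chooses the residue in Section 4.3 uniformly at random. It runs the scheduler for $O(\lambda b)$ ticks, and each procedure of Section 6.1 up to a total budget of $O(\lambda b)$. Its recursive calls have total budget $O(\lambda^4b)$.

Suppose that $\mu\le b$. The total excess of $H$ is at most $\mu/k^3$, and each layer between $s$ and $e$ is a boundary with probability $1/\ell$. By Markov's inequality, $k^3\ell E\le2\mu$ with probability at least $1/2$. A trial makes at most $N^5$ calls, so the probability that one of them is faulty is at most $1/N$. By Lemmas 8 and 9, the trial answers with probability at least $1/3$.

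We run $O(\lambda)$ independent trials in each of the four directions. Then $\mathrm{Test}_h$ is faulty with probability at most $N^{-6}$, as required. In a simple system, one run of the scheduler per direction with a fixed residue suffices, and by induction no call is ever faulty.

Let $C_h$ be the running time of $\mathrm{Test}_h$ per unit of budget. Selecting a link takes $O(k)$ time, so $C_0=O(\lambda)$ and $C_h=O(\lambda^5)(C_{h-1}+k)$. Hence $C_h\le k\lambda^{O(h+1)}$. Each level of the recursion stores $O(k)$ words. To decide reachability, take $h=\lceil\log_kL\rceil$ and $b=KN$, and repeat until an answer is returned.

**Theorem 1.** *Let $k$ be a power of two with $\log^3N\le k\le N$. Reachability in a door system with $N$ doors and $L+1$ layers can be decided without error in*
$$k^{O(1)}\cdot N\cdot L^{O(\log\log N/\log k)}$$
*expected time and $O(k\log^2N)$ bits of space. For simple systems the algorithm is deterministic.*

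Taking $k=(\log N)^{\Theta(1/\varepsilon)}$ bounds the time by $NL^{\varepsilon/2}(\log N)^{O(1/\varepsilon)}$. In particular, reachability in an embedded layered planar digraph takes deterministic $O(N^{1+\varepsilon})$ time and polylogarithmic space. Taking $\log k=\Theta(\sqrt{\log N\log\log N})$ balances the two overheads. Combining these choices with Lemma 2 gives the main result.

**Theorem 2.** *Let $\sigma$ and $\tau$ be polygonal curves in $\mathbb R^d$, for a fixed $d$, with $m\le n$ vertices and integer coordinates of $O(\log n)$ bits. One can compute $d_F(\sigma,\tau)^2$ exactly*

*(i) in $O(mn^{1+\varepsilon})$ expected time and $(\log n)^{O(1/\varepsilon)}$ bits of space, for any fixed $\varepsilon\in(0,1)$, and*

*(ii) in $mn\cdot2^{O(\sqrt{\log n\log\log n})}$ expected time and $2^{O(\sqrt{\log n\log\log n})}$ bits of space.*

*The same bounds hold deterministically for $\tilde d_F(\sigma,\tau)^2$.*

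## 7 Conclusion

Up to a factor $n^\varepsilon$, restricting the memory to polylogarithmic size costs nothing against the fastest known algorithms for the Fréchet distance. Our algorithm does not improve their running time, and it is open whether $mn\log^{O(1)}n$ time is possible in polylogarithmic space. Randomness is used only to place the slab boundaries, so a deterministic placement would derandomize Theorem 2. The binary searches rely on bounded precision, and we leave open the extension to arbitrary real coordinates.
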